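\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Norm}[1]{\Big\lVert #1\Big\rVert}
\newcommand{\HS}[1]{\lVert #1\rVert_{\rm HS}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks

\title{Stochastic convolutions driven by stable noise\\ without contractivity}
\author{Claude}
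\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be a strongly continuous semigroup on a Hilbert space. We show that stochastic convolutions of $S$ with a standard $\alpha$-stable cylindrical L\'evy process have c\`adl\`ag paths and satisfy a maximal inequality whenever $\limsup_{t\downarrow0}\norm{S(t)}<1/\sin(\pi/\alpha)$. For each $\alpha\in(1,2]$, both conclusions fail for an analytic semigroup which attains this constant. In particular, stochastic convolutions with a Brownian motion need not have a continuous, or even a bounded, modification. For $\alpha<2$ and integrands that are integrable in time to a power larger than $\alpha$, we obtain c\`adl\`ag paths for every semigroup.
\end{abstract}

\section{Introduction}

Mild solutions of stochastic evolution equations are built from convolutions
\begin{equation}\label{eq.conv}
X_\Psi(t)=\int_0^t S(t-s)\Psi(s)\ud L(s),\qquad t\in[0,T],
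\end{equation}
where $S$ is a strongly continuous semigroup on a Hilbert space $H$, the process $\Psi$ is predictable and $L$ is the noise. Stopping arguments, tightness in path space and uniform error bounds all require that $X_\Psi$ has regular paths and that its supremum can be estimated. Since $X_\Psi$ is not a martingale, neither property is automatic.

Both properties are classical for contraction semigroups. Whether they hold for all semigroups is a long-standing problem, even when $L$ is a Brownian motion; see Veraar and Weis \cite{VW} and the survey by van Neerven and Veraar \cite{NV}. We are not aware of an earlier answer.

In this article we solve the problem for standard $\alpha$-stable cylindrical noise with $\alpha\in(1,2]$. The answer depends on the number
\[
m(S):=\limsup_{t\downarrow 0}\norm{S(t)}\in[1,\infty).
\]
If $m(S)<1/\sin(\pi/\alpha)$, then $X_\Psi$ has a c\`adl\`ag modification for all integrands with paths in $L^\alpha$, and
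\begin{equation}\label{eq.max}
\sup_{r>0}r^\alpha P\Big(\sup_{t\in[0,T]}\norm{X_\Psi(t)}>r\Big)\le C\,\E\int_0^T\HS{\Psi(s)}^\alpha\ud s .
\end{equation}
If $m(S)=1/\sin(\pi/\alpha)$, then all modifications of $X_\Psi$ can be unbounded. For $\alpha=2$ the critical constant is $1$, and we obtain a counterexample for Brownian motion. The full statement is Theorem \ref{th.main}.

The case of quasi-contractions, $\norm{S(t)}\le e^{\omega t}$, goes back to Kotelenez \cite{Kotelenez}. Hausenblas and Seidler \cite{HS} derived it from a unitary dilation; see also Peszat and Zabczyk \cite{PZ}. Zhu, Brze\'zniak and Hausenblas \cite{ZBH} treated jump noise and contractions on smooth Banach spaces. For Wiener noise, Veraar and Weis \cite{VW} replaced contractivity by a bounded $H^\infty$-calculus, which again provides a dilation. The factorisation method of Da Prato, Kwapie\'n and Zabczyk \cite{DKZ} applies to every semigroup. However, it needs integrands in $L^q$ with $q>2$, and it produces continuous paths, so it is unsuitable for jump noise.

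Our starting point is the work \cite{KR} of Kosmala and Riedle on equations with cylindrical stable noise. Extending an argument of Gin\'e and Marcus \cite{GM}, they prove \eqref{eq.max} for $S=\Id$. They truncate the increments of the integral at the very level $r$ whose exceedance is to be estimated, count the large increments, and apply Doob's inequality to the small ones. For the paths of the convolution they assume contractivity and use the dilation. We apply their truncation to the convolution itself, and their tail estimate is the only bound on the noise that we use. What has to be found is a substitute for Doob's inequality.

The proof rests on the following four arguments.
\begin{itemize}
\item[(a)] Cut a martingale into consecutive blocks and evaluate the convolutions of the blocks at a common random time. Up to a controlled error, the resulting vectors in $L^2(\Omega;H)$ form a basic sequence whose basis constant is close to the bound of the semigroup. We show this by comparing the random time with a slightly later quantile of its conditional distribution. This is the main new step.
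\item[(b)] Basic sequences in a Hilbert space satisfy upper $\ell^q$-estimates for some $q>1$; see Gurari\u{\i} and Gurari\u{\i} \cite{GG}, James \cite{James}, and also McCarthy and Schwartz \cite{MS}. We need the best exponent. It comes from the angle condition of Helson and Szeg\H{o} \cite{HeSz} together with the usual proof of Kolmogorov's inequality for conjugate functions, and it is the source of the constant $1/\sin(\pi/\alpha)$.
\item[(c)] Iterating (a) and (b) bounds the convolution of a martingale whose increments have comparable size. Iterations of this kind are familiar from Pisier \cite{Pisier} and from Christ and Kiselev \cite{CK}. The truncation of \cite{KR}, performed at all levels $2^{-j}r$, then gives \eqref{eq.max}.
\item[(d)] The counterexample uses a diagonal semigroup on a conditional basis, as in Baillon and Cl\'ement \cite{BC}. The basis is of the weighted trigonometric type introduced by Babenko \cite{Babenko}. The integrand excites one mode after another. After a negative increment it waits until that mode has decayed, so that only the positive increments accumulate.
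\end{itemize}

Section \ref{sec.prelim} collects the facts on stable integrals that we need. Section \ref{sec.aux} contains two lemmas on bases in Hilbert spaces. In Section \ref{sec.tail} we derive tail and moment estimates for convolutions of discrete martingales. The main result is stated and proved in Section \ref{sec.conv}.

\section{Preliminaries}\label{sec.prelim}

Let $U$ and $H$ be separable real Hilbert spaces, let $T>0$ and $\alpha\in(1,2]$, and let $(\Omega,\F,(\F_t),P)$ satisfy the usual conditions. A standard $\alpha$-stable cylindrical L\'evy process is a family of continuous linear maps $L(t)\colon U\to L^0(\Omega)$ whose finite-dimensional projections are $(\F_t)$-L\'evy processes and for which $\E e^{iL(t)u}=e^{-t\norm{u}^\alpha}$. For $\alpha=2$ this is a multiple of a cylindrical Brownian motion. For $U=\R$ it is a real symmetric stable process.

For $q\ge\alpha$ let $\Lambda_q$ be the space of predictable processes $\Psi$, with values in the Hilbert--Schmidt operators from $U$ to $H$, such that
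\[
\norm{\Psi}_q:=\Big(\int_0^T\HS{\Psi(s)}^q\ud s\Big)^{1/q}<\infty\quad\text{a.s.}
\]
We say that $\Psi_n\to\Psi$ in $\Lambda_q$ if $\norm{\Psi_n-\Psi}_q\to0$ in probability. A step process is an adapted process which takes finitely many values and is constant on the intervals $(t_{i-1},t_i]$ of a deterministic partition. The step processes on dyadic partitions of $[0,T]$ are dense in $\Lambda_q$. We write $D$ for the set of dyadic points of $[0,T]$, including $T$.

The stochastic integral was constructed by Jakubowski and Riedle \cite{JR} for adapted c\`agl\`ad integrands. By \cite[Th.\ 2]{KR}, or by Doob's inequality if $\alpha=2$, it satisfies
\begin{equation}\label{eq.KR}
P\Big(\sup_{t\in[0,T]}\Norm{\int_0^t\Psi(s)\ud L(s)}>r\Big)\le c_\alpha r^{-\alpha}\,\E\norm{\Psi}_\alpha^\alpha,\qquad r>0 .
\end{equation}
By density and stopping, the integral and \eqref{eq.KR} extend to $\Lambda_\alpha$; see also \cite{BR}. The integral has c\`adl\`ag paths and commutes with stopping and with bounded operators on $H$. It maps convergence in $\Lambda_\alpha$ to uniform convergence in probability. Since $\alpha>1$, estimate \eqref{eq.KR} also gives convergence in $L^1(\Omega;H)$ of suitable approximating step integrals when $\E\norm{\Psi}_\alpha^\alpha<\infty$. In that case the integral is therefore a martingale.

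In Section \ref{sec.aux} the variable $\zeta=e^{ix}$ runs through the unit circle, $\int$ denotes integration against $\mathrm{d}x/2\pi$, and $\mathcal H^1$, $\mathcal H^2$ are the Hardy spaces. We often use that $p\mapsto\sin(\pi/p)$ is continuous and increasing on $(1,2]$. The letter $C$ denotes constants that may change from line to line.

\section{Auxiliary analytical lemmas}\label{sec.aux}

\subsection{An upper estimate for basic sequences}

\begin{Lemma}\label{le.basis}
Let $M\ge1$ and $q\in(1,2)$ satisfy $M\sin(\pi/q)<1$. Let $z_1,\dots,z_K$ be vectors in a real Hilbert space such that
\begin{equation}\label{eq.basis}
\Norm{\sum_{j\le l}c_jz_j}\le M\Norm{\sum_{j\le K}c_jz_j}\qquad\text{for all }l\le K\text{ and }c\in\R^K .
\end{equation}
Then $\norm{\sum_j z_j}^2\le CK^{2/q-1}\sum_j\norm{z_j}^2$, where $C$ depends only on $M$ and $q$.
\end{Lemma}

\begin{proof}
We may assume $M>1$. Put $s=2-2/q\in(0,1)$ and $\kappa=\sqrt{1-M^{-2}}$. Since $\sin(\pi s/2)=\sin(\pi/q)$, we have $\cos(\pi s/2)>\kappa$.

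In the complexified space, \eqref{eq.basis} holds for complex coefficients. Let $Z(\zeta)=\sum_j\zeta^jz_j$ and $w=\norm{Z}^2$. For a trigonometric polynomial $c=\sum_kc_k\zeta^k$, Parseval's identity gives
\[
\int|c|^2w=\sum_{n\in\mathbb Z}\Norm{\sum_jc_{n-j}z_j}^2 .
\]
Replacing $c$ by $c_+=\sum_{k\ge1}c_k\zeta^k$ restricts each inner sum to $j\le n-1$. Hence
\[
\int|c_+|^2w\le M^2\int|c|^2w .
\]
As $w$ is bounded, this extends to all $c\in L^2$.

Take $\varphi=(1-\zeta)^{-s/2}\in\mathcal H^2$ and $c=\zeta\varphi-\kappa\bar\varphi$, so that $c_+=\zeta\varphi$. With $J=\int|\varphi|^2w$ we obtain
\[
(1-\kappa^2)J\le(1+\kappa^2)J-2\kappa\re\int\zeta\varphi^2w,
\qquad\text{that is,}\qquad \re\int\zeta\varphi^2w\le\kappa J .
\]
On the other hand, $|\arg\varphi^2|\le\pi s/2$ and $|(1-\zeta)\varphi^2|\le2$, so $\re(\zeta\varphi^2)\ge\cos(\pi s/2)|\varphi|^2-2$. It follows that
\[
\big(\cos(\pi s/2)-\kappa\big)J\le2\int w=2\sum_j\norm{z_j}^2 .
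\]

Finally, let $D_K=\sum_{j=1}^K\zeta^j$. Then $\sum_jz_j=\int Z\,\overline{D_K}$ and $|D_K|\le\min\{K,2/|1-\zeta|\}$. The Cauchy--Schwarz inequality yields
\[
\Norm{\sum_jz_j}^2\le J\int|D_K|^2|1-\zeta|^s\le CK^{1-s}J .
\]
Since $1-s=2/q-1$, the proof is complete.
\end{proof}

\subsection{An extremal basis}

The next lemma shows that the exponent in Lemma \ref{le.basis} cannot be improved.

\begin{Lemma}\label{le.example}
For each $\beta\in(1,2)$ there is $k_\beta>0$ with the following property. For every $N\in\mathbb N$ there is a real Hilbert space $E$ with a basis of unit vectors $e_1,\dots,e_N$ such that
\begin{enumerate}
\item the projections $P_l\big(\sum_jc_je_j\big)=\sum_{j\le l}c_je_j$ satisfy $\norm{P_l}\le M_\beta:=1/\sin(\pi/\beta)$;
\item $\norm{\sum_jc_je_j}\ge k_\beta N^{1/\beta-1}\sum_jc_j$ whenever all $c_j\ge0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $b=2/\beta-1\in(0,1)$ and $G=\big((1+\zeta)/(1-\zeta)\big)^b\in\mathcal H^1$. On the circle, $G=we^{\pm i\pi b/2}$ with $w=|\cot(x/2)|^b$. Consequently
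\[
|w-\cos(\pi b/2)G|=\sin(\pi b/2)\,w .
\]
Let $E$ be the real span of $e_j=\zeta^j/(\int w)^{1/2}$, $j=1,\dots,N$, with the inner product $\re\int f\bar gw$.

If $f$ is in the range and $g$ in the kernel of $P_l$, then $g\bar f$ is a polynomial in $\zeta$ without constant term. Thus $\int g\bar fG=0$, and so $|\langle f,g\rangle|\le\sin(\pi b/2)\norm{f}\norm{g}$. This implies
\[
\norm{f+g}\ge\cos(\pi b/2)\norm{f}=\sin(\pi/\beta)\norm{f},
\]
which is (i).

For $|x|\le1/N$ and $c_j\ge0$ we have $\re\sum_jc_j\zeta^j\ge\cos(1)\sum_jc_j$ and $w\ge|x|^{-b}$. Integrating over this arc gives (ii), because $(b-1)/2=1/\beta-1$.
\end{proof}

\section{Tail and moment estimates}\label{sec.tail}

In this section $M\ge1$, and $(R_{k,i})_{1\le i\le k\le n}$ are deterministic operators on $H$ with
\[
R_{k,k}=\Id,\qquad R_{k,j}R_{j,i}=R_{k,i}\quad(i\le j\le k),\qquad\norm{R_{k,i}}\le M .
\]
For a sequence $d=(d_1,\dots,d_n)$ of $H$-valued martingale differences with respect to a filtration $(\G_i)_{0\le i\le n}$ we write
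\[
Y_k(d)=\sum_{i\le k}R_{k,i}d_i,\qquad Y^*(d)=\max_{k\le n}\norm{Y_k(d)},\qquad V(d)=\sum_{i\le n}\norm{d_i}.
\]
No constant will depend on $n$, on $H$, on the filtration, or on the operators other than through $M$.

We first show that stopping the martingale increases the convolution at a random time by little more than the factor $M$.

\begin{Lemma}\label{le.cut}
Let $d$ be square-integrable, let $\sigma$ be a stopping time with values in $\{0,\dots,n\}$, and put $d_i'=d_i\1_{\{i\le\sigma\}}$. For every random variable $\tau$ with values in $\{1,\dots,n\}$ and all $\varepsilon,\eta\in(0,1)$ we have
\[
\E\norm{Y_\tau(d')}^2\le(1+\varepsilon)M^2\,\E\norm{Y_\tau(d)}^2+\frac{8M^2}{\varepsilon\eta}\sum_i\E\norm{d_i}^2+\eta\,\E Y^*(d')^2 .
\]
\end{Lemma}

\begin{proof}
Step 1. Let $\G=\G_\sigma$. All the variables $Y_k(d')$ are $\G$-measurable. For a fixed index $u$ define
\[
\rho_u=\max_{k\le u}\Norm{\sum_{\sigma<i\le k}R_{u,i}d_i}.
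\]
For $A\in\G$ the sums, multiplied by $\1_A$, form a martingale in $k$. Doob's inequality therefore gives
\[
\E[\rho_u^2\mid\G]\le\Gamma:=4M^2\,\E\Big[\sum_i\norm{d_i}^2\Bigm|\G\Big].
\]
As $\Gamma$ does not depend on $u$, the same bound holds for every $\G$-measurable index $u$. On the event $\{\sigma\le\tau\le u\}$ we have
\[
R_{u,\tau}Y_\tau(d)=Y_u(d')+\sum_{\sigma<i\le\tau}R_{u,i}d_i ,
\]
and hence
\begin{equation}\label{eq.later}
\norm{Y_u(d')}^2\le(1+\varepsilon)M^2\norm{Y_\tau(d)}^2+\tfrac2\varepsilon\rho_u^2 .
\end{equation}

Step 2. Let $F(k)=P(\tau\le k\mid\G)$ and $Q(v)=\min\{k:F(k)\ge v\}$ for $v\in(0,1)$. Enlarge the probability space by an independent uniform variable $\vartheta$ on $(0,1)$ and put
\[
W=F(\tau-1)+\vartheta\big(F(\tau)-F(\tau-1)\big).
\]
Then $W$ is uniform on $(0,1)$ and independent of $\G$, and $\tau=Q(W)$ a.s. With $v_0=F(\sigma-1)$, the events $\{\tau\ge\sigma\}$ and $\{W>v_0\}$ coincide a.s.

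For $v\in(0,1)$ consider the event
\[
B_v=\{v-\eta<W\le v\}\cap\{v\ge v_0+\eta\}.
\]
It is contained in $\{\sigma\le\tau\le Q(v)\}$, and $P(B_v\mid\G)=\eta\1_{\{v\ge v_0+\eta\}}$. We multiply \eqref{eq.later} for $u=Q(v)$ by $\1_{B_v}$ and condition on $\G$. This gives
\[
\eta\1_{\{v\ge v_0+\eta\}}\norm{Y_{Q(v)}(d')}^2\le(1+\varepsilon)M^2\,\E\big[\norm{Y_\tau(d)}^2\1_{B_v}\bigm|\G\big]+\tfrac2\varepsilon\Gamma .
\]
Since $\int_0^1\1_{B_v}\ud v\le\eta\1_{\{\tau\ge\sigma\}}$, integration in $v$ yields
\begin{equation}\label{eq.quantile}
\int_0^1\1_{\{v\ge v_0+\eta\}}\norm{Y_{Q(v)}(d')}^2\ud v\le(1+\varepsilon)M^2\,\E\big[\norm{Y_\tau(d)}^2\1_{\{\tau\ge\sigma\}}\bigm|\G\big]+\frac{2\Gamma}{\varepsilon\eta}.
\end{equation}

Step 3. We have
\[
\E\big[\norm{Y_\tau(d')}^2\bigm|\G\big]=\int_0^1\norm{Y_{Q(v)}(d')}^2\ud v .
\]
The range $v\le v_0$ contributes $\E[\norm{Y_\tau(d)}^2\1_{\{\tau<\sigma\}}\mid\G]$, because $Y_\tau(d')=Y_\tau(d)$ on $\{\tau<\sigma\}$. The range $v_0<v<v_0+\eta$ contributes at most $\eta Y^*(d')^2$. The remaining range is covered by \eqref{eq.quantile}. Adding the three parts and taking expectations proves the lemma.
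\end{proof}

\begin{Proposition}\label{pr.budget}
Let $q\in(1,2)$ and $M\sin(\pi/q)<1$. If $N\ge1$, and almost surely $\norm{d_i}\le1$ for all $i$ and $V(d)\le N$, then
\[
\E Y^*(d)^2\le CN^{2/q-1}\,\E V(d),
\]
where $C$ depends only on $M$ and $q$.
\end{Proposition}

\begin{proof}
Let $b(N)$ be the least constant such that $\E Y^*(d)^2\le b(N)\E V(d)$ for all such $d$ and all families $(R_{k,i})$ bounded by $M$. Since $Y^*(d)\le MV(d)$, we have $b(N)\le M^2N$. Choose $q_1\in(q,2)$ and $\varepsilon\in(0,1)$ such that $M_1=\sqrt{1+\varepsilon}\,M$ satisfies $M_1\sin(\pi/q_1)<1$.

Let $K\ge4$ be an integer and $N\ge K$. Define $\sigma_0=0$, $\sigma_K=n$ and
\[
\sigma_j=n\wedge\min\Big\{k:\sum_{i\le k}\norm{d_i}\ge jN/K\Big\},\qquad 1\le j<K .
\]
The blocks $d^j_i=d_i\1_{\{\sigma_{j-1}<i\le\sigma_j\}}$ are martingale differences, and $V(d^j)\le N/K+1\le2N/K$. Let $\tau$ be the first index at which $\norm{Y_k(d)}$ is maximal, and put
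\[
z_j=Y_\tau(d^j)\in L^2(\Omega;H),\qquad a_j=\Big(b(2N/K)+\frac{8M^2K}{\varepsilon}\Big)\E V(d^j).
\]
Then $\norm{z_j}^2\le\E Y^*(d^j)^2\le a_j$.

We apply Lemma \ref{le.cut} to $\sum_jc_jd^j$ with $\sigma=\sigma_l$ and $\eta=1/K$. The blocks have disjoint supports, $\norm{d_i}^2\le\norm{d_i}$, and
\[
Y^*\Big(\sum_{j\le l}c_jd^j\Big)^2\le K\sum_jc_j^2\,Y^*(d^j)^2 .
\]
Hence
\[
\Norm{\sum_{j\le l}c_jz_j}^2\le M_1^2\Norm{\sum_{j\le K}c_jz_j}^2+\sum_{j\le K}c_j^2a_j .
\]
To absorb the last term, let $f_1,\dots,f_K$ be the standard basis of $\R^K$ and set
\[
\tilde z_j=\big(z_j,\sqrt{a_j/\varepsilon}\,f_j\big)\in L^2(\Omega;H)\oplus\R^K .
\]
Because $1+1/\varepsilon\le M_1^2/\varepsilon$, the vectors $\tilde z_j$ satisfy \eqref{eq.basis} with the constant $M_1$. Lemma \ref{le.basis} gives
\[
\E Y^*(d)^2=\Norm{\sum_jz_j}^2\le\Norm{\sum_j\tilde z_j}^2\le CK^{2/q_1-1}(1+1/\varepsilon)\sum_ja_j .
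\]
As $\sum_jV(d^j)=V(d)$, we conclude that
\[
b(N)\le C_1K^{2/q_1-1}\big(b(2N/K)+K\big),\qquad N\ge K,
\]
where $C_1$ does not depend on $K$ or $N$.

Now fix $K$ so large that $C_1K^{2/q_1-1}+1\le(K/2)^{2/q-1}$. Then
\[
b(N)+K\le(K/2)^{2/q-1}\big(b(2N/K)+K\big),\qquad N\ge K .
\]
The bound $b(N)+K\le(M^2+1)KN^{2/q-1}$ holds for $1\le N<K$, and by induction it follows for all $N\ge1$.
\end{proof}

We now truncate at the level of the tail, as in the proof of \cite[Th.\ 2]{KR}, with Proposition \ref{pr.budget} in the role of Doob's inequality.

\begin{Theorem}\label{th.tail}
Let $p\in(1,2)$ and $M\sin(\pi/p)<1$. Every sequence $d$ of martingale differences satisfies
\[
P(Y^*(d)>r)\le C\sum_i\E\min\Big\{\frac{\norm{d_i}^p}{r^p},\frac{\norm{d_i}}r\Big\},\qquad r>0,
\]
where $C$ depends only on $M$ and $p$.
\end{Theorem}

\begin{proof}
We may take $r=1$. Denote the sum on the right-hand side by $\mu$, and choose $p<p_1<q<2$ with $M\sin(\pi/q)<1$. Define
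\[
g_i^0=d_i\1_{\{\norm{d_i}>1\}},\qquad g_i^j=d_i\1_{\{2^{-j}<\norm{d_i}\le2^{1-j}\}}\quad(j\ge1),
\]
and $d_i^j=g_i^j-\E[g_i^j\mid\G_{i-1}]$. Then $d=\sum_{j\ge0}d^j$ a.s., so $Y^*(d)\le\sum_jY^*(d^j)$. Since $\E V(d^0)\le2\mu$, Markov's inequality gives $P(Y^*(d^0)>1/2)\le4M\mu$.

Fix $j\ge1$ and let $h=2^{j-2}d^j$. Then $\norm{h_i}\le1$ and $\E V(h)\le2^{jp}\mu$. Let $h'$ be the sequence $h$ stopped at the first index $k$ with $\sum_{i\le k}\norm{h_i}\ge N:=2^{jp_1}$. Then $V(h')\le2N$ and
\[
P(h'\neq h)\le P(V(h)\ge N)\le2^{-j(p_1-p)}\mu .
\]
Put $r_j=r_0\,2^{-j(1-p_1/q)}$, where $r_0$ is chosen so that $\sum_{j\ge1}r_j=1/2$. Proposition \ref{pr.budget} for $h'$ and Chebyshev's inequality yield
\[
P(Y^*(d^j)>r_j)\le2^{-j(p_1-p)}\mu+Cr_j^{-2}\,2^{-2j}\,2^{jp_1(2/q-1)}\,2^{jp}\mu\le C2^{-j(p_1-p)}\mu .
\]
Summing over $j$ completes the proof.
\end{proof}

\begin{Corollary}\label{co.weak}
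Let $p\in(1,2)$ and $M\sin(\pi/p)<1$. There is a constant $C$, depending only on $M$ and $p$, such that
\begin{enumerate}
\item $\E Y^*(d)^p\le C\sum_i\E\norm{d_i}^p$;
\item $\sup_{r>0}r^pP(Y^*(d)>r)\le C\sum_i\sup_{x>0}x^pP(\norm{d_i}>x)$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Apply Theorem \ref{th.tail} with an exponent $q\in(p,2)$ such that $M\sin(\pi/q)<1$. Part (i) follows from
\[
\int_0^\infty r^{p-1}\min\{(x/r)^q,x/r\}\ud r=\Big(\frac1{q-p}+\frac1{p-1}\Big)x^p .
\]
For (ii), let $\xi\ge0$ satisfy $P(\xi>x)\le ax^{-p}$ for all $x>0$. Then
\[
\E\min\{(\xi/r)^q,\xi/r\}\le ar^{-p}\Big(\int_0^1qx^{q-1-p}\ud x+\int_1^\infty x^{-p}\ud x\Big),
\]
and both integrals are finite.
\end{proof}

\section{Stochastic convolutions}\label{sec.conv}

Let $S$ be a strongly continuous semigroup on $H$ with generator $A$, and let $L$ be a standard $\alpha$-stable cylindrical L\'evy process on $U$.

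\begin{Definition}
For $\Psi\in\Lambda_\alpha$, the \emph{stochastic convolution} $X_\Psi$ is the process given, almost surely for each fixed $t$, by \eqref{eq.conv}.
\end{Definition}

\begin{Theorem}\label{th.main}
Let $\alpha\in(1,2]$ and $T>0$.
\begin{enumerate}
\item If $m(S)<1/\sin(\pi/\alpha)$, then for every $\Psi\in\Lambda_\alpha$ the process $X_\Psi$ has a c\`adl\`ag modification. This modification satisfies \eqref{eq.max} with a constant depending only on $\alpha$, $T$ and $S$.
\item Let $U=\R$. There exist a separable Hilbert space $H$, a compact, bounded analytic semigroup $S$ on $H$ with $m(S)=1/\sin(\pi/\alpha)$, and a predictable process $\Psi$ with $\norm{\Psi}_\alpha\le1$, such that every modification of $X_\Psi$ is almost surely unbounded on each interval $[0,\delta]$, $0<\delta\le T$.
\item If $\alpha<2$ and $\Psi\in\Lambda_q$ for some $q>\alpha$, then $X_\Psi$ has a c\`adl\`ag modification for every strongly continuous semigroup $S$.
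\end{enumerate}
\end{Theorem}

Subsections \ref{ss.paths}--\ref{ss.finite} prepare the proof, which is completed in Subsection \ref{ss.proof}.

\begin{Remark}
Part (i) is void for $\alpha=2$. In this case (ii) provides an analytic semigroup with $\norm{S(t)}\to1$ as $t\downarrow0$ whose convolution with a real Brownian motion is unbounded. By \cite{Kotelenez}, this semigroup is not quasi-contractive in any equivalent Hilbert norm. Nevertheless, (i) applies to it for every $\alpha<2$.

More generally, each semigroup satisfies the hypothesis of (i) when $\alpha$ is close enough to $1$. The hypothesis is optimal among conditions on $m(S)$. It is not necessary for an individual semigroup, since it suffices to verify it in an equivalent Hilbert norm.
\end{Remark}

\begin{Remark}
Integrating the tail in \eqref{eq.max}, as in \cite[Cor.\ 3]{KR}, gives
\[
\E\sup_{t\in[0,T]}\norm{X_\Psi(t)}^p\le C\big(\E\norm{\Psi}_\alpha^\alpha\big)^{p/\alpha},\qquad 0<p<\alpha .
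\]
Part (iii) is a counterpart for stable noise of the result in \cite{DKZ}. It covers all integrands with bounded paths, in particular those arising from equations with a bounded diffusion coefficient.
\end{Remark}

The link with Section \ref{sec.tail} is as follows. Let $t_0<t_1<\dots<t_n$ be points of $[0,T]$, let $\Psi$ vanish on $[0,t_0]$, and assume $\E\norm{\Psi}_\alpha^\alpha<\infty$. Put
\begin{equation}\label{eq.discrete}
R_{k,i}=S(t_k-t_i),\qquad d_i=\int_{t_{i-1}}^{t_i}S(t_i-s)\Psi(s)\ud L(s),\qquad\G_i=\F_{t_i}.
\end{equation}
Then the $d_i$ are martingale differences and $X_\Psi(t_k)=Y_k(d)$. If $\norm{S(t)}\le M$ for $t\le t_n-t_0$, then \eqref{eq.KR} gives
\begin{equation}\label{eq.dtail}
P(\norm{d_i}>x)\le c_\alpha M^\alpha x^{-\alpha}\,\E\int_{t_{i-1}}^{t_i}\HS{\Psi(s)}^\alpha\ud s .
\end{equation}

\subsection{Construction of a c\`adl\`ag modification}\label{ss.paths}

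The following approximation argument is standard.

\begin{Lemma}\label{le.paths}
Let $q\ge\alpha$. Assume that $\sup_{t\in D}\norm{X_{\Psi_n}(t)}\to0$ in probability whenever $\Psi_n\to0$ in $\Lambda_q$. Then $X_\Psi$ has a c\`adl\`ag modification for every $\Psi\in\Lambda_q$.
\end{Lemma}

\begin{proof}
For large $n$, the operators $J_n=n(n-A)^{-1}$ are uniformly bounded, and they converge strongly to $\Id$. Hence $\Psi_n:=J_n\Psi\to\Psi$ in $\Lambda_q$. Let $I_n=\int_0^\cdot\Psi_n\ud L$. Since $AJ_n$ is bounded, both $I_n$ and $AI_n$ are c\`adl\`ag.

For a partition $0=s_0<\dots<s_l=t$, summation by parts gives
\[
\sum_iS(t-s_i)\big(I_n(s_i)-I_n(s_{i-1})\big)=I_n(t)+\sum_i\int_{s_{i-1}}^{s_i}S(t-s)AI_n(s_{i-1})\ud s .
\]
As the mesh tends to zero, the left-hand side converges to $X_{\Psi_n}(t)$ in probability. The right-hand side converges almost surely to
\[
\tilde X_n(t):=I_n(t)+\int_0^tS(t-s)AI_n(s)\ud s .
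\]
Thus $\tilde X_n$ is a c\`adl\`ag modification of $X_{\Psi_n}$. By assumption, $(\tilde X_n)$ is a Cauchy sequence for uniform convergence in probability. Its c\`adl\`ag limit is a modification of $X_\Psi$, because $X_{\Psi_n}(t)\to X_\Psi(t)$ in probability for each $t$.
\end{proof}

\subsection{Integrands of higher integrability}\label{ss.higher}

\begin{Proposition}\label{pr.higher}
Let $\alpha<2$ and $q>\alpha$, and let $S$ be any strongly continuous semigroup. There is a constant $C$ such that, for all $\Psi\in\Lambda_q$ and $r,R>0$,
\[
P\Big(\sup_{t\in D}\norm{X_\Psi(t)}>r\Big)\le C(R/r)^\alpha+P(\norm{\Psi}_q\ge R).
\]
\end{Proposition}

\begin{proof}
By scaling we may assume $T=R=1$, and only $r\ge1$ needs a proof. Let $M=\sup_{t\le1}\norm{S(t)}$, $c=c_\alpha M^\alpha$ and $\gamma=1-\alpha/q$.

Step 1. Let $\Psi$ be a step process on the grid $t_i=i2^{-n}$ with $\norm{\Psi}_q\le1$, and use the notation \eqref{eq.discrete}. Given $\G_{i-1}$, the variable $d_i$ is symmetric and satisfies
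\[
P(\norm{d_i}>x\mid\G_{i-1})\le cx^{-\alpha}\mu_i,\qquad \mu_i:=\int_{t_{i-1}}^{t_i}\HS{\Psi(s)}^\alpha\ud s .
\]
Call $I=(k2^{-l},(k+1)2^{-l}]\subset(0,1]$ a dyadic interval of level $l$. For $l\le n$, H\"older's inequality gives $\sum_{t_i\in I}\mu_i\le2^{-l\gamma}$. In particular, $P(\max_i\norm{d_i}>r)\le cr^{-\alpha}$.

Fix $j\ge1$. By symmetry, the variables
\[
d_i^j=d_i\1_{\{r2^{-j}<\norm{d_i}\le r2^{1-j}\}}
\]
are martingale differences. For a dyadic interval $I$ with right endpoint $t_I$ define
\[
Z_I=\sum_{t_i\in I}S(t_I-t_i)d_i^j,\qquad N_I=\#\{i:t_i\in I,\ d_i^j\ne0\}.
\]
Put $\nu=cr^{-\alpha}2^{j\alpha}$. Summing over the intervals of one level, we have
\[
\sum_I\E N_I\le\nu,\qquad\sum_I\E\norm{Z_I}^2\le M^2(r2^{1-j})^2\nu ,
\]
where the second bound uses the orthogonality of martingale differences.

Let $\ell=\min\{n,\lceil j\alpha/\gamma\rceil\}$. We claim that $\E N_I^2\le(1+2c)\E N_I$ for every interval $I$ of level $\ell$. If $\ell=n$, this holds because $N_I\le1$. Otherwise, given $\G_i$, the expected number of indices $i'>i$ counted by $N_I$ is at most $\nu2^{-\ell\gamma}\le c$, and the claim follows by expanding the square.

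Each interval $(0,t_k]$ is the disjoint union of at most one dyadic interval from each of the levels $0,\dots,\ell$ and of an initial part of one interval of level $\ell$. Therefore
\[
Y^*(d^j)\le M\sum_{l=0}^{\ell}\ \max_{I\text{ of level }l}\norm{Z_I}+Mr2^{1-j}\max_{I\text{ of level }\ell}N_I .
\]
Bounding the square of each maximum by the corresponding sum of squares, we obtain
\[
\big(\E Y^*(d^j)^2\big)^{1/2}\le C(\ell+2)\,r2^{-j}\nu^{1/2}\le Cj\,2^{-j(1-\alpha/2)}\,r^{1-\alpha/2}.
\]
The right-hand side is summable in $j$. On the event $\{\max_i\norm{d_i}\le r\}$ we have $d=\sum_{j\ge1}d^j$. Chebyshev's inequality thus gives $P(Y^*(d)>r)\le Cr^{-\alpha}$, with $C$ independent of $n$.

Step 2. Let $\Psi$ be any step process on this grid. Set it to zero from the first interval $(t_{i-1},t_i]$ for which $\int_0^{t_i}\HS{\Psi(s)}^q\ud s>1$. The result is again a step process, and it equals $\Psi$ on $\{\norm{\Psi}_q\le1\}$. Hence
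\[
P\Big(\max_k\norm{X_\Psi(t_k)}>r\Big)\le Cr^{-\alpha}+P(\norm{\Psi}_q>1),
\]
and the same holds on every finer grid.

For general $\Psi\in\Lambda_q$, approximation by step processes and the Portmanteau theorem give the asserted bound for each finite subset of $D$. Monotone convergence completes the proof.
\end{proof}

\subsection{A finite-dimensional construction}\label{ss.finite}

In this subsection $U=\R$, so that integrands are vector-valued.

\begin{Lemma}\label{le.block}
Let $1<\beta<\alpha\le2$, let $J=(a,a+\theta]\subset(0,T]$, and let $R,\delta>0$. There exist a finite-dimensional Hilbert space $E$, a semigroup $S(t)=e^{tA}$ on $E$, a predictable $E$-valued process $\psi$ vanishing outside $J$, and a finite set $F\subset J$, such that
\begin{equation}\label{eq.sg}
\norm{S(t)}\le M_\beta e^{-t/\theta},\qquad\norm{tAS(t)}\le M_\beta\qquad\text{for all }t>0,
\end{equation}
and
\[
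\norm{\psi}_\alpha\le1,\qquad P\Big(\max_{t\in F}\norm{X_\psi(t)}>R\Big)\ge1-\delta .
\]
\end{Lemma}

\begin{proof}
Step 1. Let $N\ge4$, and take $E$ and $e_1,\dots,e_N$ from Lemma \ref{le.example}. Define
\[
w_j=\theta N^{-2j},\qquad\lambda_j=N/w_j,\qquad Ae_j=-\lambda_je_j .
\]
Let $\phi$ be a function on $(0,\infty)$ which vanishes at infinity. The operator $e_j\mapsto\phi(\lambda_j)e_j$ equals
\[
\sum_{l<N}\big(\phi(\lambda_l)-\phi(\lambda_{l+1})\big)P_l+\phi(\lambda_N)P_N .
\]
Its norm is therefore at most $M_\beta$ times the total variation of $\phi$ on $[\lambda_1,\infty)$. The choices $\phi(\lambda)=e^{-\lambda t}$ and $\phi(\lambda)=\lambda te^{-\lambda t}$ give \eqref{eq.sg}, since $\lambda_1\ge1/\theta$.

Step 2. Put $\tau_0=a$ and define recursively, for $j=1,\dots,N$,
\[
\xi_j=\frac{L(\tau_{j-1}+w_{j+1})-L(\tau_{j-1})}{w_{j+1}^{1/\alpha}},\qquad\tau_j=\tau_{j-1}+w_{j+1}+w_j\1_{\{\xi_j<0\}} .
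\]
The $\tau_j$ are stopping times with finitely many values. The $\xi_j$ are independent and distributed as $L(1)$. From $\sum_{k\ge j}w_k\le2w_j$ we get $\tau_N-a\le4w_1\le\theta$. Let $F\subset J$ be the set of values of $\tau_N$, and define
\[
\psi(s)=\sum_{j=1}^N(Nw_{j+1})^{-1/\alpha}\,\1_{(\tau_{j-1},\,\tau_{j-1}+w_{j+1}]}(s)\,S(s-\tau_{j-1})e_j .
\]
This process is predictable. Since $\norm{S(s)e_j}\le1$, it satisfies $\norm{\psi}_\alpha\le1$.

For fixed $t$, the integrand $S(t-s)\psi(s)$, $s\le t$, is constant in $s$ on each of the $N$ intervals in this sum. Hence, for $t\in F$ and almost surely on $\{\tau_N=t\}$,
\[
X_\psi(t)=N^{-1/\alpha}\sum_{j=1}^Ne^{-\lambda_j(\tau_N-\tau_{j-1})}\,\xi_j\,e_j .
\]

Step 3. If $\xi_j\ge0$, then
\[
\tau_N-\tau_{j-1}\le2\sum_{k>j}w_k\le4w_{j+1},
\]
so the exponential factor is at least $e^{-4/N}\ge e^{-1}$. If $\xi_j<0$, then $\tau_N-\tau_{j-1}\ge w_j$, so the factor is at most $e^{-N}$. We apply Lemma \ref{le.example}(ii) to the terms with $\xi_j\ge0$ and the triangle inequality to the others. This gives
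\[
\max_{t\in F}\norm{X_\psi(t)}\ge N^{-1/\alpha}\Big(e^{-1}k_\beta N^{1/\beta-1}\sum_{j=1}^N\xi_j^+-e^{-N}\sum_{j=1}^N\xi_j^-\Big).
\]
We have $0<\E\xi_1^\pm<\infty$ and $\beta<\alpha$. By the law of large numbers, the right-hand side tends to infinity in probability as $N\to\infty$. It remains to choose $N$ large.
\end{proof}

\subsection{Proof of the main result}\label{ss.proof}

\begin{proof}[Proof of Theorem \ref{th.main}]
The first two steps prove (i), the third proves (iii), and the last two prove (ii).

(1) Assume $m(S)<1/\sin(\pi/\alpha)$, which forces $\alpha<2$. Choose $T_0>0$ such that $M:=\sup_{t\le T_0}\norm{S(t)}$ satisfies $M\sin(\pi/\alpha)<1$. Let $\E\norm{\Psi}_\alpha^\alpha<\infty$.

Suppose first that $\Psi$ vanishes outside an interval $(a,a']$ with $a,a'\in D$ and $a'-a\le T_0$. For a grid $a=t_0<\dots<t_n=a'$, Corollary \ref{co.weak}(ii) with $p=\alpha$, together with \eqref{eq.discrete} and \eqref{eq.dtail}, gives
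\[
P\Big(\max_k\norm{X_\Psi(t_k)}>r\Big)\le Cr^{-\alpha}\,\E\norm{\Psi}_\alpha^\alpha .
\]
The constant does not depend on the grid, so the bound holds for the supremum over $D\cap[a,a']$. Moreover, $X_\Psi(t)=0$ for $t\le a$ and $X_\Psi(t)=S(t-a')X_\Psi(a')$ for $t\ge a'$.

A general $\Psi$ is a sum of such processes, and their number depends only on $T/T_0$. Consequently,
\begin{equation}\label{eq.dyadic}
P\Big(\sup_{t\in D}\norm{X_\Psi(t)}>r\Big)\le Cr^{-\alpha}\,\E\norm{\Psi}_\alpha^\alpha .
\end{equation}

(2) Let $\Psi\in\Lambda_\alpha$ and $R>0$. Stop $\Psi$ when $\int_0^t\HS{\Psi(s)}^\alpha\ud s$ reaches $R^\alpha$. Then \eqref{eq.dyadic} yields
\[
P\Big(\sup_{t\in D}\norm{X_\Psi(t)}>r\Big)\le C(R/r)^\alpha+P(\norm{\Psi}_\alpha\ge R).
\]
Thus Lemma \ref{le.paths} applies with $q=\alpha$ and provides a c\`adl\`ag modification. For this modification the supremum over $D$ equals the supremum over $[0,T]$, so \eqref{eq.dyadic} becomes \eqref{eq.max}. This proves (i).

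(3) Part (iii) follows from Proposition \ref{pr.higher} and Lemma \ref{le.paths}.

(4) Let $\beta_n\in(1,\alpha)$ increase to $\alpha$. For each $n\ge1$ apply Lemma \ref{le.block} with
\[
\beta=\beta_n,\qquad J=J_n:=(2^{-n}T,2^{1-n}T],\qquad R=n2^n,\qquad\delta=2^{-n}.
\]
Denote the resulting objects by $E_n$, $S_n$, $\psi_n$ and $F_n$. Let $H=\bigoplus_nE_n$ be the orthogonal sum and $S=\bigoplus_nS_n$.

By \eqref{eq.sg}, the semigroup $S$ is bounded by $M_{\beta_1}$. It is strongly continuous on finite sums, and hence on $H$. The second bound in \eqref{eq.sg} shows that $S$ is a bounded analytic semigroup. The first shows that $\norm{S_n(t)}\to0$ as $n\to\infty$ for each $t>0$, so $S(t)$ is compact.

For fixed $n$ we have $\norm{S_n(t)}\to1$ as $t\downarrow0$, because $E_n$ is finite-dimensional. Hence
\[
m(S)\le\lim_{n\to\infty}M_{\beta_n}=1/\sin(\pi/\alpha).
\]

(5) Put $\Psi=\sum_n2^{-n}\psi_n$. The intervals $J_n$ are disjoint, so $\Psi$ is predictable and $\norm{\Psi}_\alpha^\alpha\le\sum_n2^{-n\alpha}\le1$. The component of $X_\Psi(t)$ in $E_n$ is $2^{-n}X_{\psi_n}(t)$. By the Borel--Cantelli lemma, almost surely
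\[
\max_{t\in F_n}\norm{X_\Psi(t)}>n\qquad\text{for all sufficiently large }n .
\]
This statement involves only the countable deterministic set $\bigcup_nF_n$, so it holds for every modification of $X_\Psi$. Since $F_n\subset(0,2^{1-n}T]$, every modification is almost surely unbounded on each interval $[0,\delta]$.

Finally, (i) excludes $m(S)<1/\sin(\pi/\alpha)$. Hence $m(S)=1/\sin(\pi/\alpha)$, and (ii) is proved.
\end{proof}

\end{document}
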